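\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\vep}{\varepsilon}
\newcommand{\e}{\mathrm{e}}

\title{The survival probability for $k$-particle annihilation\\ at and above the critical dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Particles perform independent random walks on $\Z^d$, and any $k$ of them that share a site annihilate together at rate $\lambda$. We determine the exact asymptotics of the survival probability of a particle, and hence of the density, for all $k\ge3$, all $d\ge1$, all $\lambda\in(0,\infty)$ and all Poisson initial densities. Three-particle annihilation on $\Z$ is at its upper critical dimension. We prove that its density is asymptotic to $(\log t/(2\sqrt3\pi t))^{1/2}$, whatever the rate and the initial density, as predicted by Lee in 1994. In every other case the density is asymptotic to an explicit multiple of $t^{-1/(k-1)}$. We also show that the rescaled survivors converge to a Poisson process. The proof, like one of van der Hofstad and Holmes, involves a weak bound, self-repellence and subsequential limits, here in a system with no monotonicity and no known probabilistic dual.
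\end{abstract}

\section{Introduction and results}

In an annihilating random walk, particles move independently on $\Z^d$ and disappear in pairs when they meet. The exact asymptotics of the density are known from work of Bramson and Griffeath \cite{BG} and Arratia \cite{Arr}. The density has order $t^{-1/2}$ for $d=1$, order $(\log t)/t$ for $d=2$, and order $1/t$ for $d\ge3$. For $d\ge2$, the survivors become Poisson after rescaling \cite{Arr}. These results rest on duality with the voter model, which expresses the density through the survival probability of a critical population.

Suppose instead that $k\ge3$ particles must meet for a reaction to occur. This is the process $kA\to\varnothing$. The rate equation $\rho'=-c\rho^k$ suggests that the density decays like $t^{-1/(k-1)}$. Kang, Meakin, Oh and Redner \cite{KMOR} argued that this is correct above the critical dimension $2/(k-1)$. Three-particle annihilation on $\Z$ is then exactly critical. A density of order $(\log t/t)^{1/2}$ was predicted for such reactions by several methods \cite{Kra,Lee,OSLB}, and Lee \cite{Lee} computed a universal amplitude by the renormalization group; see \cite{THV} for a review. To our knowledge, not even the order of magnitude has been proved. In this paper we prove the prediction, including the amplitude, and we treat all the other pairs $(k,d)$ with $k\ge3$ at the same time.

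We now define the model. Fix $k\ge3$, $d\ge1$ and $\lambda,\rho_0\in(0,\infty)$. Place independent Poisson($\rho_0$) numbers of particles at the sites of $\Z^d$. The particles follow independent continuous-time simple random walks with jump rate one, whose transition kernel we denote by $p_t$. Each set of $k$ particles carries an independent Poisson clock of rate $\lambda$. The set \emph{rings} at $(t,x)$ if its clock ticks at time $t$ while all its members are at $x$. If they are all alive, this is a \emph{reaction}, and they all die. Dead particles keep moving, but have no further effect.

Let $\eta_t(x)$ be the number of living particles at $x$ at time $t$, and let $\rho(t)=\EE\eta_t(0)$. The \emph{survival probability} $\theta_t$ is the probability that one extra particle, added at time $0$, is alive at time $t$. By the Mecke formula, $\rho(t)=\rho_0\theta_t$. The \emph{$r$-point function} $\rho^{(r)}_t(x_1,\dots,x_r)$ is the expected number of ordered $r$-tuples of distinct living particles at $x_1,\dots,x_r$ at time $t$. Put
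\begin{equation}\label{defs}
g(t)=\sum_x p_t(x)^k,\qquad \kappa(t)=\Big(\frac1\lambda+\int_0^t g(u)\,du\Big)^{-1},\qquad
m(t)=\Big(\frac{(k-2)!}{\kappa(t)\,t}\Big)^{1/(k-1)}.
\end{equation}
One can think of $\kappa(t)$ as the effective reaction rate on time scale $t$. Our main result is the following.

\begin{Theorem}\label{thm-main}
For all $k\ge3$, $d\ge1$ and $\lambda,\rho_0\in(0,\infty)$, we have $\rho_0\theta_t=\rho(t)\sim m(t)$ as $t\to\infty$. In particular, for $k=3$ and $d=1$,
\begin{equation}\label{crit}
\rho(t)\sim\Big(\frac{\log t}{2\sqrt3\,\pi t}\Big)^{1/2}.
\end{equation}
In all other cases $\kappa(\infty)>0$, and $\rho(t)\sim\big((k-2)!/(\kappa(\infty)t)\big)^{1/(k-1)}$.
\end{Theorem}

The two special forms follow from the local central limit theorem. It gives $g(t)\asymp(1+t)^{-(k-1)d/2}$ in general, and $g(t)\sim1/(2\sqrt3\pi t)$ when $k=3$ and $d=1$. Our walk on $\Z$ has diffusion constant $D=1/2$, so \eqref{crit} is the predicted law $(\log t/(4\sqrt3\pi Dt))^{1/2}$. Our second result describes the survivors.

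\begin{Theorem}\label{thm-poisson}
As $t\to\infty$, the point process $\sum_x\eta_t(x)\delta_{m(t)^{1/d}x}$ converges in distribution to the Poisson process of unit intensity on $\R^d$. All its moment measures converge vaguely to those of the limit.
\end{Theorem}

\paragraph{Earlier work.}
Van den Berg and Kesten \cite{BK1,BK2} developed a duality-free approach to two-particle reactions in transient dimensions, based on an approximate rate equation. The closest rigorous result that we know is due to Stephenson \cite{Ste}. He extended their method to related threshold models, in which several particles must meet, in dimensions that are large compared with the threshold. Hammond and Rezakhanlou \cite{HR} derived a kinetic equation for two-particle coagulation in the critical dimension $d=2$, in a dilute scaling limit. Exact formulas in one dimension (for recent examples see \cite{PTZ,Sni}) concern two-particle reactions, in which living particles cannot cross.

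\paragraph{The method.}
Our proof takes its first step and some terminology from, and resembles in outline, the argument by which van der Hofstad and Holmes \cite{HH} identified the survival probability of high-dimensional lattice models. They first obtain a bound of the right order from a recursion over scales, adapted from \cite{KN}. They then pass to subsequential limits, which the $r$-point functions determine up to an unknown mass at zero. Finally they remove that mass by restarting at an intermediate time and using \emph{self-repellence}, that is, domination by independent copies.

Here the random variable of interest is the local density on the diffusive scale, divided by $m(t)$. The analogue of self-repellence is Lemma \ref{lem-repel}: reactions are dominated by the rings of freely moving particles restarted at an earlier time. The possible mass at zero corresponds to large empty regions. These are hard to exclude, because adding particles can cause more deaths, and because in the critical case a diffusive box holds only about $\sqrt{\log t}$ particles. We exclude them by showing that a truncated mean of the local density is almost monotone across scales, and then applying a zero--one law. The idea of restarting to find the effective rate also goes back to \cite{BK1}.

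\paragraph{Other reaction schemes.}
We do not treat $kA\to\ell A$ with $\ell\ge1$, since Lemma \ref{lem-repel} uses that reacting sets are disjoint. We also do not treat instantaneous reactions or non-Poisson initial laws. Finiteness of $\lambda$ and the Poisson law are both used in \eqref{jensen}. Our argument gives no rate of convergence.

\bigskip
Section \ref{sec-upper} contains the self-repellence estimate and an upper bound of the right order. In Section \ref{sec-lower} we describe the subsequential limits and prove a matching lower bound. Section \ref{sec-const} identifies the constant and proves both theorems.

\section{Weak upper bound on the survival probability}\label{sec-upper}

We first check that the model is well defined. On a time interval of length $h$, the ranges of the particles that jump form a Poisson process of finite sets. The expected total size of those containing a given site is at most $C\rho_0h$. For small $h$, comparison with a subcritical branching process shows that overlapping ranges form finite clusters. The dynamics on successive intervals of length $h$ therefore reduce to those of finite systems. So $(\eta_t)$ is a translation-equivariant function of independent data, and is ergodic under spatial shifts. We write $\FF_t$ for the history up to time $t$.

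Let $P_t$ be the random walk semigroup, and write $\eta(f)=\sum_x\eta(x)f(x)$. Put
\[
\alpha=\frac1{k-1},\qquad n(t)=m(t)\,t^{d/2}.
\]
The function $n$ is increasing, and $n(t)\ge c\sqrt{\log t}$ for $t\ge 2$. The function $\kappa$ is slowly varying, with $\kappa(t/\log t)\sim\kappa(t)$ and $1/\kappa(t)\le C\log t$ for $t\ge2$. For $1\le i\le k-1$, define
\[
\omega_i(t)=\kappa(t)\,m(t)^{k-i}\int_0^{2t}(1+u)^{-(i-1)d/2}\,du .
\]
Then $\omega_1$ is constant, and
\begin{equation}\label{omega}
\omega_i(t)\to0\quad\text{as }t\to\infty,\qquad 2\le i\le k-1 .
\end{equation}
Indeed, if $(i-1)d\ge2$ then the integral is $O(\log t)$, while in the remaining case $i=2$, $d=1$ we have $\omega_2(t)\le C/n(t)$.

Call a positive function $f$ \emph{$L$-regular} if $f(x)\le\e^{|x-y|/L}f(y)$ for all $x,y$. For $L\ge1$, let $\phi_L(x)=\e^{-|x|/L}$, and let $\psi_L=\phi_L/\sum_x\phi_L(x)$. We use the standard bounds $p_t(x)\le C(1+t)^{-d/2}$ and, for any $a>0$,
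\begin{align}
&p_t(x)\le C_a\,t^{-d/2}\e^{-a|x|/\sqrt t}&&\text{if }t\ge1,\label{hk}\\
&c_af\le P_tf\le C_af&&\text{if $f$ is $L$-regular, $L\ge1$ and }t\le aL^2.\label{reg}
\end{align}
Regularity of $\psi_L$ also gives
\begin{equation}\label{conv}
\psi_L*\psi_{L'}\ge c\,\psi_L\quad\text{if }L'\le L,\qquad\qquad \psi_L*\psi_{L'}\le C\psi_L\quad\text{if }L'\le L/2 .
\end{equation}
By the first of these, $\phi_L\le C_a\psi_L*\phi_{L'}$ when $L'\le L\le aL'$. Jensen's inequality and translation invariance then yield, for $\beta\geq0$,
\begin{equation}\label{scale}
\EE\,\e^{\beta\eta_t(\phi_L)}\le\EE\,\e^{C_a\beta\eta_t(\phi_{L'})}\qquad\text{whenever }L\le aL'.
\end{equation}
Finally, ignoring all deaths after a time $s\le t$ gives, for $f\ge0$,
\begin{equation}\label{free}
\EE[\e^{\eta_t(f)}\mid\FF_s]\le\exp\big(\eta_s(P_{t-s}(\e^f-1))\big),\qquad
\rho_t^{(r)}(x_1,\dots,x_r)\le\EE\prod_{i=1}^rP_{t-s}\eta_s(x_i).
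\end{equation}

The effective rate $\kappa$ enters through the following renewal estimate.

\begin{Lemma}\label{lem-ring}
Start $k$ particles at $y_1,\dots,y_k$, and put $h_u(x)=\prod_ip_u(x-y_i)$. Let $0\le a<b$, and let $(\zeta,Y)$ be the first ring of this set after time $a$. For every $\sigma>0$,
\begin{equation}\label{ring1}
\kappa(b-a)\int_a^b\sum_xh_u(x)\,du\le\PP(\zeta\le b)\le\kappa(\sigma)\int_a^{b+\sigma}\sum_xh_u(x)\,du .
\end{equation}
If $f$ is $L$-regular and $\sigma\ge1$, then
\begin{equation}\label{ring2}
\EE[f(Y);\zeta\le b]\le\kappa(\sigma)\,\e^{C\sqrt\sigma/L}\int_a^{b+\sigma}\sum_xf(x)h_u(x)\,du .
\end{equation}
\end{Lemma}

\begin{proof}
The rings have intensity $\lambda h_u(x)$. By the strong Markov property, the expected number of rings in $[\zeta,\zeta+\sigma]$, given the past at $\zeta$, is $1+\lambda\int_0^\sigma g=\lambda/\kappa(\sigma)$. This gives both bounds in \eqref{ring1}. For $u\le\sigma$, the probability measure $p_u^k/g(u)$ has first absolute moment at most $C\sqrt\sigma$, by \eqref{hk}. So Jensen's inequality gives $\sum_zp_u(z)^kf(Y+z)\ge g(u)f(Y)\e^{-C\sqrt\sigma/L}$. Counting rings with weight $f$ now proves \eqref{ring2}.
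\end{proof}

\begin{Lemma}[Self-repellence]\label{lem-repel}
Let $s\le a<b$ and $\sigma\ge1$, and let $f\le1$ be $L$-regular. Let $R$ be the sum of $f(x)$ over all reactions $(t,x)$ with $t\in(a,b]$, and put
\[
\Lambda=\frac{\kappa(\sigma)\,\e^{C\sqrt\sigma/L}}{k!}\int_a^{b+\sigma}\sum_xf(x)\big(P_{u-s}\eta_s(x)\big)^k\,du .
\]
Then $\EE[R\mid\FF_s]\le\Lambda$, and $\EE[\e^{\beta R}\mid\FF_s]\le\exp((\e^\beta-1)\Lambda)$ for all $\beta>0$.
\end{Lemma}

\begin{proof}
Condition on $\FF_s$. For a $k$-set $I$ of particles alive at time $s$, let $Z_I$ be the value of $f$ at its first ring in $(a,b]$, with $Z_I=0$ if there is none. By \eqref{ring2}, $\sum_I\EE Z_I\le\Lambda$. A set can react only at its first ring, so $R\le\sum_IZ_I$. Moreover, reacting sets are disjoint. Expanding a product therefore gives
\[
\e^{\beta R}\le\sum_{\mathcal I}\prod_{I\in\mathcal I}(\e^{\beta Z_I}-1),
\]
where $\mathcal I$ runs over all finite families of disjoint $k$-sets. The factors in each product are independent, as in the disjointness lemma of Erd\H os and Tetali \cite{ET}. Hence the expectation is at most $\prod_I(1+\EE[\e^{\beta Z_I}-1])$. To finish, note that $\e^{\beta Z_I}-1\le(\e^\beta-1)Z_I$.
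\end{proof}

\begin{Theorem}\label{thm-upper}
There are $\beta_0,C>0$ such that $\EE\exp(\beta_0\eta_t(\phi_{\sqrt t}))\le\e^{Cn(t)}$ for all $t\ge1$.
\end{Theorem}

\begin{proof}
\emph{Step 1: a crowded cube loses a fixed fraction of its particles.}
Let $s$ be large and $\gamma$ small. Consider a group of $q=\lfloor\gamma n(s)\rfloor$ particles that start in a cube of side $\lceil\sqrt s\rceil$. Call a $k$-subset \emph{active} if it rings during $[s/2,s]$. By \eqref{ring1} and the local central limit theorem, this has probability of order
\[
\pi_s:=\kappa(s)\,s^{1-(k-1)d/2}=(k-2)!\,n(s)^{1-k}.
\]

Let $I$ and $J$ be $k$-subsets with $|I\cap J|=i\in[1,k-1]$. Apply \eqref{ring1} to $J$ from the first ring of $I$ in $[s/2,s]$. The $i$ shared particles are then at one site. The other $k-i$ members of $J$ are independent of $I$, and their laws at times after $s/2$ are bounded by $Cs^{-d/2}$. Treating the opposite order in the same way, we get
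\[
\PP(I\text{ and }J\text{ are active})\le C\pi_s\,\kappa(s)\,s^{-(k-i)d/2}\int_0^{2s}(1+u)^{-(i-1)d/2}\,du .
\]
So the expected number of overlapping active pairs is at most $Cq^k\pi_s\sum_i\gamma^{k-i}\omega_i(s)\le C\gamma q^k\pi_s$.

Let $\nu$ be the maximal number of disjoint active subsets. It is at least the number of active subsets minus the number of overlapping active pairs. Fixing $\gamma$ small, we obtain $\EE\nu\ge c_0q$ for all $s\ge s_0$.

Label the particles, and attach to each one its trajectory and the clocks of the subsets in which it has the largest label. Changing one of these $q$ independent blocks changes $\nu$ by at most one. The bounded differences inequality \cite{McD} gives
\begin{equation}\label{group}
\EE\,\e^{-\beta\nu}\le\e^{-\beta c_0q+\beta^2q/8}\le\e^{-\beta c_0q/2},\qquad0\le\beta\le4c_0 .
\end{equation}
Every active subset has a dead member at time $s$, whatever the other particles do. Thus at least $\nu$ members of the group die.

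\emph{Step 2: a contraction.}
Let $\phi=\phi_{A\sqrt s}$, with $A$ a large constant, and condition on $\FF_t$. Tile $\Z^d$ by cubes of side $\lceil\sqrt s\rceil$. In each cube, divide the living particles into groups of size $q$, leaving fewer than $q$ over. For a group $\mathcal G$, let $\nu_{\mathcal G}$ be as in Step 1 for the interval $[t,t+s]$, and let $\phi_{\mathcal G}$ be the minimum of $\phi$ on its cube. Then
\[
\eta_{t+s}(\phi)\le\eta_t(\phi)-\sum_{\mathcal G}\phi_{\mathcal G}\nu_{\mathcal G}+\sum_X\big(\phi(X_{t+s})-\phi(X_t)\big)_+ ,
\]
where $X$ runs over the particles alive at time $t$.

For large $A$ we have $\sum_{\mathcal G}q\phi_{\mathcal G}\ge\frac12\eta_t(\phi)-C_Aq$. The terms of the last sum are independent, lie in $[0,1]$, and have means at most $C\phi(X_t)/A$. The variables $\nu_{\mathcal G}$ are also independent of each other. We separate the two sums by Cauchy--Schwarz, use \eqref{group}, and fix $A$ large. This gives constants $c,\beta_1>0$ such that
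\begin{equation}\label{contract}
\EE[\e^{\beta\eta_{t+s}(\phi)}\mid\FF_t]\le\exp\big(\beta(1-c)\eta_t(\phi)+C\beta n(s)\big),\qquad0\le\beta\le\beta_1,\ s\ge s_0 .
\end{equation}

\emph{Step 3: induction over scales.}
Let $s_i=4^is_0$. Choose an integer $N$ with $(1-c)^NC_2\le\frac12$, where $C_2$ is the constant in \eqref{scale} for $a=2$. Put $t_0=0$, $t_i=t_{i-1}+Ns_i$, and
\[
x_i=\log\EE\exp\big(\beta_1\eta_{t_i}(\phi_{A\sqrt{s_i}})\big).
\]
Applying \eqref{contract} $N$ times, then \eqref{scale} and Jensen's inequality, gives $x_i\le\frac12x_{i-1}+Cn(s_i)$. Since $x_0<\infty$ and $n$ is increasing, $x_i\le Cn(s_i)$. For $t\ge1$ in $[t_i,t_{i+1}]$ we have $t\asymp s_i$. The theorem now follows, for small $\beta_0$, from \eqref{free}, \eqref{reg} and \eqref{scale}.
\end{proof}

By Theorem \ref{thm-upper} and \eqref{scale}, for $t\ge1$, $1\le L\le a\sqrt t$ and $p\ge1$,
\begin{equation}\label{tails}
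\PP\big(\eta_t(\phi_L)>C_an(t)\big)\le\e^{-n(t)},\qquad\|\eta_t(\phi_L)\|_p\le C_{a,p}\,n(t).
\end{equation}
Using \eqref{free} with $s=t/2$, \eqref{hk} and H\"older's inequality, we deduce that
\begin{equation}\label{rpoint}
\rho_t^{(r)}\le C_r\,m(t)^r\qquad(t\ge2,\ r\ge1).
\end{equation}
In particular, $\theta_t\le Cm(t)\to0$.

\section{Weak lower bound: removing the mass at zero}\label{sec-lower}

For an integer $K\ge2$, put $T_j=K^j$, $L_j=\sqrt{T_j}$, $m_j=m(T_j)$ and $n_j=n(T_j)$. The normalized local density at scale $j$ is
\[
W_j(y)=\eta_{T_j}\big(\psi_{L_j}(\cdot-y)\big)/m_j,\qquad W_j=W_j(0).
\]
By \eqref{tails}, each moment of $W_j$ is bounded in $j$. The aim of this section is the following theorem.

\begin{Theorem}\label{thm-lower}
There are $K$ and $\delta>0$ such that, almost surely, $W_j>\delta/2$ for all large $j$.
\end{Theorem}

We call a sequence of numbers \emph{negligible} if it is $O(j^{-p})$ for every $p$. A sequence of events is negligible if its probabilities are. Recall that $n_j\ge c\sqrt j$.

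We begin by describing the subsequential limits, for any fixed $K$. Define the measures
\[
\mu^j_\tau=\frac1{n_j}\sum_x\eta_{\tau T_j}(x)\,\delta_{x/L_j},\qquad
D^j=\frac k{n_j}\sum_{\text{reactions }(t,x)}\delta_{(t/T_j,\,x/L_j)} .
\]
Our \emph{test functions} are $\chi_{\ell,y}(x)=\e^{-|x-y|/\sqrt\ell}$, with $\ell>0$ and $y\in\R^d$ rational. Let $Q_\tau$ be the Brownian semigroup with generator $\Delta/(2d)$. A \emph{profile} is a continuous function $u$ on $(0,\infty)\times\R^d$ such that $0\le u(\tau,x)\le C_0\tau^{-\alpha}$ and
\begin{equation}\label{profile}
u(\tau)=Q_{\tau-\sigma}u(\sigma)-\int_\sigma^\tau Q_{\tau-v}D(v)\,dv\qquad(0<\sigma<\tau)
\end{equation}
for some measurable $D$ with $0\le D\le\alpha u^k$. The constant $C_0$ is fixed in the next proof.

\begin{Lemma}\label{lem-limit}
There are countably many negligible sequences of events $(\mathcal B^l_j)_j$, $l\ge1$, with the following property. Suppose that outcomes $\mathsf w_j$ are given along a subsequence, and that for each $l$ we have $\mathsf w_j\notin\mathcal B_j^l$ eventually. Then there are a further subsequence and a profile $u$ such that, at these outcomes, $\mu^j_\tau(\chi)\to\int u(\tau)\chi$ for all rational $\tau>0$ and all test functions $\chi$.
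\end{Lemma}

\begin{proof}
Fix rationals $0<\sigma<\sigma'<\tau$ and $\vep>0$, and a test function $\chi=\chi_{\ell,y}$. Let $f(x)=\chi(x/L_j)$, $s=\sigma T_j$ and $t=\tau T_j$. Define
\begin{equation}\label{mart}
M=\eta_t(f)-\eta_s(P_{t-s}f)+k\sum_{\text{reactions }(v,x),\ s<v\le t}P_{t-v}f(x).
\end{equation}
This is the total increment on $[s,t]$ of the martingales $P_{t-v}f(X_v)$, each stopped at the death of its particle $X$. Thus $\EE[M\mid\FF_s]=0$. By \eqref{reg} and regularity of $P_{t-v}f$, a jump from $x$ changes the sum by at most $Cf(x)/L_j$. The predictable quadratic variation is therefore at most $CT_j^{-1}\int_s^t\eta_v(f)\,dv$. The Burkholder--Rosenthal inequality and \eqref{tails} give $\|M\|_p\le C_p\sqrt{n_j}$ for every $p$.

Write $h^j_\sigma(v,x)=P_{(v-\sigma)T_j}\eta_s(\lfloor L_jx\rfloor)/m_j$. Each of the following statements fails only on a negligible sequence of events:
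\begin{enumerate}
\item[(i)] $\mu_\tau^j(\chi)\le C\tau^{d/2-\alpha}$, where $C$ depends on $(\tau,\ell,y)$ only through $\ell/\tau$;
\item[(ii)] $|M|\le\vep n_j$;
\item[(iii)] $\displaystyle\int_{(\sigma',\tau]\times\R^d}\chi\,dD^j\le(1+\vep)\,\alpha\int_{\sigma'}^{\tau+\vep}\!\!\int\chi(x)\,h_\sigma^j(v,x)^k\,dx\,dv+\vep$.
\end{enumerate}
Statement (i) is \eqref{tails}, and (ii) follows from the moment bound on $M$. For (iii), use Lemma \ref{lem-repel} with a small fixed $\beta$ and with $T_j/\log T_j$ in the role of its parameter $\sigma$. The constant comes from the identity $\kappa(T_j)T_jm_j^{k-1}/(k-1)!=\alpha$. We let the $\mathcal B^l_j$ be the failures of these countably many statements.

Now take outcomes as in the lemma. By (i), along a subsequence $\mu^j_\tau$ converges to a measure $\mu_\tau$ for every rational $\tau$. As $\ell$ is arbitrary, convergence holds against all continuous, exponentially decaying functions. By (i), (ii) and \eqref{reg}, we may assume that $D^j$ converges to a measure $D$ in the same sense, locally in time. The local central limit theorem gives $h^j_\sigma(v,x)\to Q_{v-\sigma}\mu_\sigma(x)$. For $v\in[\sigma',\tau+\vep]$, (i) and \eqref{hk} dominate $h_\sigma^j(v,x)$ by $C_a\e^{a|x|}$ for every $a>0$.

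By (i) with $\ell=\tau$, the function $Q_{v-\sigma}\mu_\sigma$ is bounded for $v-\sigma$ bounded away from zero. It is at most $C_0v^{-\alpha}$ for $v\in[2\sigma,3\sigma]$, where $C_0$ does not depend on $\sigma$. Pass to the limit in (iii), and let $\vep,\ell\downarrow0$. This shows that $D$ has a density, and that
\begin{equation}\label{Dbound}
D(v,x)\le\alpha\big(Q_{v-\sigma}\mu_\sigma(x)\big)^k\quad\text{for all rational }\sigma<v,\text{ for a.e. }(v,x).
\end{equation}
In particular, $D$ is bounded on compact time intervals.

Passing to the limit in (ii), for rational $\sigma<\tau$ we get
\[
\mu_\tau=Q_{\tau-\sigma}\mu_\sigma-\int_\sigma^\tau Q_{\tau-v}D(v)\,dv .
\]
The right side is a continuous function $u(\tau,x)$ on $\{\tau>\sigma\}$, and it does not depend on $\sigma$. It satisfies \eqref{profile} and $0\le u\le C_0\tau^{-\alpha}$. Finally, $Q_{v-\sigma}u(\sigma)\to u(v)$ as $\sigma\uparrow v$, so \eqref{Dbound} gives $D\le\alpha u^k$.
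\end{proof}

Every profile satisfies, for $0<\sigma<\tau$ and with $C=\alpha C_0^{k-1}$,
\begin{align}
&(\sigma/\tau)^{C}\,Q_{\tau-\sigma}u(\sigma)\le u(\tau)\le Q_{\tau-\sigma}u(\sigma),\label{comp1}\\
&u(\tau)\ge(b^{1-k}+\tau-\sigma)^{-\alpha}\quad\text{if }u(\sigma)\ge b>0\text{ everywhere}.\label{comp2}
\end{align}
The upper bound is immediate. For either lower bound, let $w$ be $u$ minus the claimed bound. Then $w$ is a bounded mild solution of the heat equation with $w(\sigma)\ge0$, and its source is at least $-qw$ for a bounded function $q$. The maximum principle gives $w\ge0$.

\begin{Lemma}\label{lem-harnack}
For rational $0<\sigma<\tau$ and a test function $\chi$, there are $c,C>0$ such that, for every $\vep>0$, outside a negligible sequence of events,
\[
c\,\mu^j_\sigma(\chi)-\vep\le\mu_\tau^j(\chi)\le C\mu_\sigma^j(\chi)+\vep .
\]
\end{Lemma}

\begin{proof}
By \eqref{comp1} and regularity of $\chi$, there are $c,C>0$ such that every profile satisfies $c\int u(\sigma)\chi\le\int u(\tau)\chi\le C\int u(\sigma)\chi$. Suppose that the failure event had probability at least $j^{-p}$ along a subsequence. For each $l$, it would then eventually contain outcomes outside $\mathcal B^1_j\cup\dots\cup\mathcal B_j^l$. A diagonal choice and Lemma \ref{lem-limit} would produce a profile violating one of these bounds.
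\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-lower}]
We will show that $\Phi_j=\EE[W_j\wedge\delta]$ is almost increasing in $j$. The reason is that few particles die where the density is small, while the normalization $m_j$ keeps decreasing.

\emph{Step 1: restarting one scale earlier.}
Let $K\ge16k^2$, and write $L=L_{j+1}$ and $f=\phi_{L/(2k)}$. Define
\[
U_j=\sum_y\psi_{L/(2k)}(y)W_j(y),\qquad V_j=\eta_{T_{j-1}}(\psi_L)/m_{j-1}.
\]
Apply \eqref{mart} to $f$ on $[T_j,T_{j+1}]$. Together with $\psi_L\ge c\,\psi_{L/(2k)}$, \eqref{reg} and \eqref{conv}, this gives
\[
W_{j+1}\ge c_*\frac{m_j}{m_{j+1}}U_j-R_j+M_j ,
\]
where $c_*>0$ \emph{does not depend on $K$}. Here $R_j$ is $C/n_j$ times the sum of $f(x)$ over the reactions in $(T_j,T_{j+1}]$. The term $M_j$ is a deterministic multiple, of order $1/n_j$, of the martingale increment \eqref{mart}. Since $m_j/m_{j+1}\to K^\alpha$, we can fix $K$ so that, for large $j$,
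\begin{equation}\label{step}
W_{j+1}\ge8U_j-R_j+M_j .
\end{equation}
From now on constants may depend on $K$.

For $u\in[T_j,2T_{j+1}]$, \eqref{hk} gives $P_{u-T_{j-1}}\eta_{T_{j-1}}(x)\le Cm_jV_j\e^{|x|/L}$. So Lemma \ref{lem-repel}, with $s=T_{j-1}$ and $\sigma=T_j$, applies with $\Lambda\le Cn_jV_j^k$. Hence
\begin{equation}\label{loss}
\EE[R_j\mid\FF_{T_{j-1}}]\le C_1V_j^k .
\end{equation}
Moreover, for each $\vep>0$, outside a negligible sequence of events,
\begin{equation}\label{whp}
W_{j+1}\ge8U_j-2C_1V_j^k-\vep,\qquad c_1V_j-\vep\le W_{j+1}\le C_2V_j+\vep .
\end{equation}
The first bound uses the exponential estimate of Lemma \ref{lem-repel} and the moment bound on \eqref{mart}. The second is Lemma \ref{lem-harnack} with $\sigma=1/K$, $\tau=K$ and $\chi=\chi_{K,0}$.

\emph{Step 2: the truncated mean.}
Choose $\delta'\in(0,1)$ with $2C_1(\delta')^{k-1}\le c_1/4$, and set $\delta=c_1\delta'/2$. Let $\delta_1\in(0,\delta')$ satisfy $C_2\delta_1\le\delta/2$; its value is fixed in Step 3. Take $\vep=c_1\delta_1/4$, and suppose that \eqref{whp} holds. There are three cases.
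\begin{itemize}
\item If $V_j\ge\delta'$, then $W_{j+1}\ge\delta$.
\item If $\delta_1<V_j<\delta'$, then $2C_1V_j^k+\vep\le c_1V_j/2\le W_{j+1}$, and so $W_{j+1}\ge4U_j$.
\item If $V_j\le\delta_1$, then $W_{j+1}\le\delta$, so truncation at $\delta$ has no effect.
\end{itemize}
On the event $\{V_j\le\delta_1\}\in\FF_{T_{j-1}}$, we take expectations in \eqref{step} and use \eqref{loss}. The event where \eqref{whp} fails contributes a negligible amount, by Cauchy--Schwarz. Altogether,
\[
\Phi_{j+1}\ge\EE[4U_j\wedge\delta]-C_1\EE[V_j^k;V_j\le\delta_1]-e_j ,
\]
where $e_j$ denotes a negligible sequence, which may change from line to line. By concavity and translation invariance,
\[
\EE[4U_j\wedge\delta]\ge\Phi_j+\Gamma_j,\qquad\text{where }\Gamma_j=\EE[4W_j\wedge\delta-W_j\wedge\delta].
\]
Note that $3\,\EE[W_j;W_j\le\delta/4]\le\Gamma_j\le3\Phi_j$.

\emph{Step 3: absorbing the error.}
Write $w=W_{j-1}(\cdot)$, which is $L_{j-1}$-regular. Put
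\[
S=\{y:w(y)>\delta/4\},\qquad H=\sum_{y\notin S}\psi_L(y)w(y).
\]
Then $\EE H\le\Gamma_{j-1}/3$. By \eqref{conv}, $V_j\asymp\sum_y\psi_L(y)w(y)$. We claim that, outside a negligible sequence of events,
\begin{equation}\label{interface}
V_j^2\le CH\quad\text{on }\{V_j\le\delta_1\},
\end{equation}
where $C$ does not depend on $\delta_1$ once $\delta_1$ is small.

This is clear if $S$ is empty. Otherwise let $y_0$ be a point of $S$ nearest to the origin. Since $w(0)\le CV_j\le\delta/(4\e)$, we have $|y_0|\ge L_{j-1}$. So at least $cL_{j-1}^d$ sites $y$ satisfy $|y|<|y_0|$ and $|y-y_0|\le L_{j-1}$. These sites lie outside $S$ and have $w(y)\ge\delta/(4\e)$. Therefore $H\ge c\,\e^{-|y_0|/L}$. On the other hand,
\[
\sum_{y\in S}\psi_L(y)w(y)\le C\e^{-|y_0|/(2L)}\sum_y\psi_{2L}(y)w(y).
\]
By \eqref{conv} and \eqref{tails}, the last sum is bounded by a constant outside a negligible sequence of events. Thus $V_j\le C(H+\sqrt H)$. Since $H\le CV_j\le C$, this proves \eqref{interface}.

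As $k\ge3$, it follows that $\EE[V_j^k;V_j\le\delta_1]\le C\delta_1\Gamma_{j-1}+e_j$. We now fix $\delta_1$ so small that, for large $j$,
\begin{equation}\label{lyap}
\Phi_{j+1}\ge\Phi_j+\Gamma_j-\tfrac1{24}\Gamma_{j-1}-e_j .
\end{equation}

\emph{Step 4: starting the recursion.}
We need a scale at which $\Phi_j$ dominates the errors. An added particle with trajectory $X$ has no effect on the others until it dies. Averaging over its clocks, and using Jensen's inequality and translation invariance,
\begin{equation}\label{jensen}
\theta_t=\EE\exp\Big(-\lambda\int_0^t\binom{\eta_s(X_s)}{k-1}ds\Big)\ge\exp\Big(-\lambda\int_0^t\EE\binom{\eta_s(0)}{k-1}ds\Big).
\end{equation}
For $s\in[2T_j,2T_{j+1}]$, \eqref{free} and \eqref{hk} bound the last integrand by $Cm_j^{k-1}\EE W_j^{k-1}$. We have $W_j^{k-1}\le C(W_j\wedge\delta)(1+W_j)^{k-1}$, so Cauchy--Schwarz gives $\EE W_j^{k-1}\le C\Phi_j^{1/2}$. Also $T_jm_j^{k-1}\le Cj$. Since $\theta_t\to0$, we conclude that $\sum_jj\,\Phi_j^{1/2}=\infty$. Hence $\Phi_J\ge J^{-6}$ for infinitely many $J$.

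For such a $J$, let $i\le J$ maximize $2^i\Phi_i$. Then $i\to\infty$ as $J\to\infty$. For large $J$ we have $\Phi_{i-1}\le2\Phi_i$ and $\Phi_i\ge2^{J-i}J^{-6}\ge i^{-6}$. We may therefore fix such an $i$ for which \eqref{lyap} holds from $i$ onwards and $\sum_{j\ge i}e_j\le\Phi_i/4$. Since $\Gamma_{i-1}\le6\Phi_i$, summing \eqref{lyap} gives
\[
\delta\ge\Phi_N\ge\tfrac12\Phi_i+\tfrac{23}{24}\sum_{j=i}^{N-1}\Gamma_j\qquad\text{for all }N>i .
\]
Thus $\liminf_j\Phi_j>0$ and $\sum_j\Gamma_j<\infty$.

\emph{Step 5: a zero--one law.}
The event $\{\limsup_jW_j>0\}$ has positive probability, because $\liminf_j\Phi_j>0$. It is translation invariant, because $\e^{-|y|/L_j}W_j\le W_j(y)\le\e^{|y|/L_j}W_j$. By ergodicity it has probability one.

Since $\sum_j\Gamma_j<\infty$, the Borel--Cantelli lemma shows that for each $b>0$, almost surely, $W_j\in[b,\delta/2]$ only finitely often. Hence $W_j>\delta/2$ infinitely often. Lemma \ref{lem-harnack}, with $\sigma=1$ and $\tau=K$, provides $b>0$ such that, almost surely for large $j$, $W_j>\delta/2$ implies $W_{j+1}\ge b$. For large $j$ this forces $W_{j+1}>\delta/2$, and the theorem follows by induction.
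\end{proof}

\section{Identifying the constant: Proofs of Theorems \ref{thm-main} and \ref{thm-poisson}}\label{sec-const}

\begin{proof}[Proof of Theorem \ref{thm-main}]
\emph{The lower bound.}
Let $K$ be as in Theorem \ref{thm-lower}. We show that, for rational $\tau>0$ and every test function $\chi$,
\begin{equation}\label{lln}
\Big(\tau^{-\alpha}\int\chi-\mu^j_\tau(\chi)\Big)_+\longrightarrow0\quad\text{in probability}.
\end{equation}
By Theorem \ref{thm-lower} and translation invariance, every subsequence has a further subsequence along which the following holds almost surely: for all $i\ge1$ and all rational $y$, eventually $W_{j-i}(\lfloor L_jy\rfloor)>\delta/2$. By Borel--Cantelli, Lemma \ref{lem-limit} applies to almost every fixed outcome. Any profile $u$ obtained along this subsequence satisfies
\[
\int u(\tau_i,x)\,\e^{-|x-y|/\sqrt{\tau_i}}\,dx\ge c\,\tau_i^{d/2-\alpha},\qquad\tau_i=K^{-i},
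\]
for all $i$ and, by continuity, all $y\in\R^d$.

Since $u(\tau_i)\le C_0\tau_i^{-\alpha}$, at least half of this lower bound comes from $|x-y|\le C\sqrt{\tau_i}$. By \eqref{comp1}, $u(2\tau_i)\ge c'\tau_i^{-\alpha}$ everywhere, with $c'>0$ independent of $i$. Apply \eqref{comp2} and let $i\to\infty$. This gives $u(\tau)\ge\tau^{-\alpha}$, which proves \eqref{lln}.

Taking expectations, $\liminf_j\rho(\tau T_j)/m_j\ge\tau^{-\alpha}$ for all rational $\tau$. As $\rho$ is decreasing and $m$ is regularly varying with index $-\alpha$, we obtain $\liminf_{t\to\infty}\rho(t)/m(t)\ge1$.

\medskip
\emph{The upper bound.}
Let $B(t)=\EE\binom{\eta_t(0)}k$, so that $\rho(s)-\rho(t)=k\lambda\int_s^tB$. Fix $0<a<b$ and $0<\vep<\min(a/4,1)$. For large $T$, put $\sigma=\vep T$, and abbreviate $m=m(T)$. Constants may depend on $a$ and $b$, but not on $\vep$ unless indicated.

For $t\in[aT,bT]$, let $F(t)$ be the expected number of $k$-sets $I$ whose members are all alive at time $t-\sigma$ and are all at the origin, dead or alive, at time $t$. We split according to the first death in $I$ during $(t-\sigma,t]$. Either there is none, or $I$ itself reacts, or a different set $J$ overlapping $I$ reacts. Thus
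\begin{equation}\label{duhamel}
F(t)=B(t)+\lambda\int_0^\sigma g(u)B(t-u)\,du+E(t),
\end{equation}
where $E(t)$ is the contribution of the third case.

To bound $F$ from below, let $Z=P_\sigma\eta_{t-\sigma}(0)$. Removing the terms of $Z^k$ in which a particle is repeated gives
\[
k!\,F(t)\ge\EE Z^k-C\sigma^{-d/2}\,\EE Z^{k-1}.
\]
Here $\EE Z^k\ge\rho(t)^k$ by Jensen's inequality, and $\EE Z^{k-1}\le C_\vep m^{k-1}$ by \eqref{tails}. Since $n(T)\to\infty$, uniformly in $t\in[aT,bT]$,
\begin{equation}\label{Flow}
k!\,F(t)\ge\rho(t)^k-o(m^k).
\end{equation}

To bound $E$, we restart at time $s=aT/2$. Put $w(x)=\eta_s(\psi_{\sqrt T}(\cdot-x))/m$. Let $J$ run over the $k$-sets that are alive at time $s$ and ring during $(3aT/4,bT]$, and let $Y_J$ be the site of the first such ring. Any reaction counted in $E(t)$ is one of these first rings.

Suppose that $|I\cap J|=i$ and that this ring occurs at time $t-u$. The $i$ shared particles are all at the origin at time $t$ with probability $p_u(Y_J)^i$. Given $\FF_s$, the other $k-i$ members of $I$ move independently of $J$. Summing over them contributes at most $(P_{t-s}\eta_s(0))^{k-i}\le(Cm\,w(0))^{k-i}$. Hence
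\[
\int_{aT}^{bT}E(t)\,dt\le C\sum_{i=1}^{k-1}m^{k-i}\int_0^\sigma\EE\sum_Jp_u(Y_J)^i\,w(0)^{k-i}\,du .
\]
By translation invariance, $\Theta_i=\EE\sum_J\mathbf 1\{Y_J=x\}w(x)^{k-i}$ does not depend on $x$. Since $w(0)\le w(x)\e^{|x|/\sqrt T}$, the expectation in the last display is at most
\[
\Theta_i\sum_xp_u(x)^i\e^{k|x|/\sqrt T}\le C\Theta_i(1+u)^{-(i-1)d/2}.
\]
We can also write $\Theta_i=\EE\sum_Jf(Y_J)$ with $f=\psi_{\sqrt T}\,w^{k-i}$. This function is $\FF_s$-measurable and $(\sqrt T/k)$-regular. So \eqref{ring2}, \eqref{hk} and \eqref{tails} give
\[
\Theta_i\le C\kappa(T)\,Tm^k\,\EE\,w(0)^{2k-i}\le C\kappa(T)\,Tm^k .
\]
Using \eqref{omega} for the terms with $i\ge2$, we arrive at
\begin{equation}\label{Eup}
\int_{aT}^{bT}E(t)\,dt\le CTm^k\Big(\vep+\sum_{i=2}^{k-1}\omega_i(T)\Big)=(C\vep+o(1))\,Tm^k .
\end{equation}

The integral over $[aT,bT]$ of the first two terms on the right of \eqref{duhamel} is at most
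\[
\frac\lambda{\kappa(\sigma)}\int_{aT-\sigma}^{bT}B(t)\,dt=\frac{\rho(aT-\sigma)-\rho(bT)}{k\,\kappa(\sigma)} .
\]
Put $A_T(\tau)=\rho(\tau T)/m(T)$. Combining this bound with \eqref{Flow}, \eqref{Eup} and $\kappa(\sigma)\sim\kappa(T)$, we find that
\[
A_T(a-\vep)-A_T(b)\ge\alpha\int_a^bA_T(\tau)^k\,d\tau-C\vep-o(1).
\]
The functions $A_T$ are decreasing, and locally bounded uniformly in $T$ by \eqref{rpoint}. Let $A$ be any subsequential limit in the sense of Helly's theorem. Letting $\vep\downarrow0$ gives $A(a)-A(b)\ge\alpha\int_a^bA^k$ at continuity points. Where $A>0$, the increasing function $A^{1-k}$ therefore has derivative at least $1$ almost everywhere. Hence $A(\tau)\le\tau^{-\alpha}$, and $\limsup_{T\to\infty}\rho(T)/m(T)\le1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-poisson}]
By \eqref{lln} and Theorem \ref{thm-main}, $\mu^j_\tau(\chi)\to\tau^{-\alpha}\int\chi$ in $L^1$. Fix a small $\vep>0$. For each large $t$, choose $s=\tau T_j\in[(1-2\vep)t,(1-\vep)t]$, with $\tau$ taken from a fixed finite set of rationals. Let $L=\sqrt{\ell T_j}$, with $\ell>0$ rational. The $\ell^1$ distance between $p_{t-s}$ and $p_{t-s}*\psi_L$ is at most $CL/\sqrt{t-s}$. Hence, for every $x$,
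\[
\EE\big|P_{t-s}\eta_s(x)-\rho(s)\big|\le C_\vep\sqrt\ell\,\rho(s)+\EE\big|\eta_s(\psi_L)-\rho(s)\big| .
\]
Letting $t\to\infty$ and then $\ell\downarrow0$ shows that the left side is $o(m(t))$.

Let $f\ge0$ be continuous with compact support, and put $f_t(x)=f(m(t)^{1/d}x)$. Let $\tilde\eta_t$ record the positions at time $t$ of all particles alive at time $s$. With $q=P_{t-s}(1-\e^{-f_t})$, independence gives
\[
\EE[\e^{-\tilde\eta_t(f_t)}\mid\FF_s]=\prod_y(1-q(y))^{\eta_s(y)} .
\]
We have $\sup q\le C_\vep/n(t)\to0$. By the previous paragraph,
\[
\eta_s(q)-\frac{\rho(s)}{m(t)}\int(1-\e^{-f})\longrightarrow0\quad\text{in }L^1 .
\]
By Theorem \ref{thm-main}, $\rho(s)/m(t)=1+O(\vep)+o(1)$. Also $\tilde\eta_t\ge\eta_t$, and
\[
\EE[\tilde\eta_t(f_t)-\eta_t(f_t)]=(\rho(s)-\rho(t))\sum_xf_t(x)=O(\vep)+o(1).
\]
Letting $\vep\downarrow0$ gives $\EE\,\e^{-\eta_t(f_t)}\to\exp(-\int(1-\e^{-f}))$, which is the Laplace functional of the Poisson process. By \eqref{rpoint}, every moment of $\eta_t(f_t)$ is bounded in $t$. The moment measures therefore converge as well.
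\end{proof}

\end{document}
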